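\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Pf}{{\sc Proof}. }
\newcommand{\EPf}{\hbox{}\hfill$\Box$\vspace{.5cm}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\g{\mathfrak{g}}
\newcommand\cK{\mathcal{K}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

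\begin{document}

\title[Representations into PGL$(n,\bC)$ and simplicial volume]{Volumes of representations into PGL$(n,\bC)$ and the simplicial volume of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Bucher, Burger and Iozzi, the volume of a representation of a closed 3-manifold group into $\PGL(n,\bC)$ is at most $n(n^2-1)/6$ times the total volume of the hyperbolic pieces. We prove that for every closed oriented 3-manifold, geometric or not, self-dual representations attain this bound up to $O(n^2)$. The simplicial volume is therefore a limit of volumes of representations. The same holds for boundary-unipotent representations of any knot group. The main tool is a version of Thurston's deformation theorem which is uniform in $n$.
\end{abstract}

\maketitle

\section{Introduction}

A representation $\rho$ of the fundamental group of a 3-manifold $M$ into $\PGL(n,\bC)$ has a volume. It is defined by the Borel class, and can be computed by decorating a triangulation with flags and applying the dilogarithm to the resulting element of the pre-Bloch group (see \cite{BFG,GTZ,DGG,BBI}). Complex conjugation changes its sign, while duality preserves it (see \cite{FW} for $n=3$, at the level of the pre-Bloch group, and also \cite{Ku}). Bucher, Burger and Iozzi \cite{BBI} computed the norm of the Borel class, which gives
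\begin{equation}\label{MW}
|\Vol(\rho)|\leq \nu_n\, v_3\|M\|,\qquad \nu_n=\frac{n(n^2-1)}{6}.
\end{equation}
Here $\|M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. If $M$ is hyperbolic, the geometric representation gives equality.

If $M$ has essential tori, the holonomies of its hyperbolic pieces usually do not fit together, and it is not clear how much of its geometry the representations can see. Derbez, Liu and Wang \cite{DLW} found closed manifolds with $\|M\|>0$ all of whose representations into $\PGL(2,\bC)$ have volume zero. They also proved that representations of positive volume appear in a finite cover (see also \cite{DLSW}). Covers do not bring us close to equality in (\ref{MW}) for $M$ itself, because a representation induced from a cover of degree $k$ reaches at most $1/k^2$ of the bound.

We show that (\ref{MW}) is nevertheless asymptotically sharp for every closed oriented 3-manifold. Let $\Vol_n(M)$ be the largest volume of a representation of $\pi_1(M)$ into $\PGL(n,\bC)$. We prove (see Theorem \ref{main}) that
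$$
\nu_n\, v_3\|M\|-C_M\,n^2\ \leq\ \Vol_n(M)\ \leq\ \nu_n\, v_3\|M\|,
$$
and consequently
$$
v_3\|M\|=\lim_{n\to\infty}\frac{6}{n^3}\Vol_n(M).
$$
No finite cover is taken. The representations which give the lower bound are self-dual, with values in $\SO(n,\bC)$.

The idea is the following. Let $\tau$ be the shape of a cusp. Near the geometric representation, the logarithms $u_i,v_i$ of the eigenvalues of the two peripheral generators satisfy $v_i\approx\tau u_i$. The two sides of a torus have different shapes, so these logarithms can only be matched modulo $2\pi i$. For each eigenvalue this leaves a lattice of solutions in the plane. The eigenvalues must be distinct, since a Jordan block remembers $\tau$. We thus need $n$ different lattice points, and hence deformations with $|u_i|$ of order $\sqrt n$.

The deformation theorems of Thurston \cite{T}, Neumann--Zagier \cite{NZ} and Menal-Ferrer--Porti \cite{MFP} describe a neighbourhood of $u=0$, with no control of its size in terms of $n$. We prove that for any $A>0$ and all large odd $n$ the deformations exist on the whole polydisc $|u_i|<A\sqrt n$, that $v_i=\tau u_i+O(n^{-1/2})$ there, and that the volume is a quadratic function of $u$ up to $O(n)$ (see Theorem \ref{uniform}). The proof uses the Weitzenb\"ock formula of Matsushima and Murakami \cite{MM}, a transversality argument modelled on Kostant's slice \cite{Ko}, and an iteration of Kuranishi type. The general scheme of building representations on the JSJ pieces and adding their volumes is the one used in rank one in \cite{DLW,DLSW}.

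A second motivation comes from boundary-unipotent representations, whose invariants lie in the Bloch group. The volume conjectures predict that quantum invariants of a satellite knot detect its simplicial volume, although the knot has no geometric representation (compare \cite{KMW}). We show that the simplicial volume of every knot is a limit of normalized volumes of boundary-unipotent representations (see Theorem \ref{knots}).

Section 2 recalls the volume of a representation and fixes notation for duality and for flat bundles on cusped manifolds. Section 3 proves the uniform deformation theorem. In Section 4 we construct representations of graph manifolds, solve the consistency relations along the tori and prove the main theorem. Section 5 contains applications, including an explicit error term when all the pieces are hyperbolic.

\section{Preliminaries}

\subsection{The volume of a representation}
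Let $M$ be a compact connected oriented 3-manifold whose boundary is a possibly empty union of tori. We write $\Vol(M)=v_3\|M\|$. This number is additive under connected sums of closed manifolds. If $M$ is irreducible with incompressible boundary, it is the sum of the volumes of the hyperbolic pieces of the JSJ decomposition (\cite{Gr,T,So} and geometrization).

\begin{theorem}[\cite{BBI}]\label{bbi}
The bounded Borel class $\beta_n\in H^3_{cb}(\PGL(n,\bC),\bR)$ has norm $\nu_nv_3$. It restricts to $\beta_{n-1}$ under the corner inclusion $\SL(n-1,\bC)\subset\SL(n,\bC)$, and to $\nu_n$ times the hyperbolic volume class under the irreducible representation of $\SL(2,\bC)$.
\end{theorem}

If $Y\subset M$ is a disjoint union of tori and spheres, then $H^3_b(M,Y)\to H^3_b(M)$ is an isometric isomorphism \cite{BBFIPP}. For $\rho:\pi_1(M)\to\PGL(n,\bC)$ one can therefore put
$$
\Vol(\rho)=\langle\rho^*\beta_n,[M,\partial M]\rangle,
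$$
and (\ref{MW}) follows. The same isomorphism shows that $\Vol(\rho)$ is additive when $M$ is cut along tori and spheres. For closed $M$ the volume takes finitely many values for each $n$ \cite{R}.

If the interior of $M$ is hyperbolic, the \emph{geometric representation} is the holonomy followed by the irreducible representation of dimension $n$. It has volume $\nu_n\Vol(M)$, and up to conjugation it is the only representation with this volume \cite{BBI}.

\subsection{The principal representation and duality}
Let $n=2r+1$, and let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\bC^n$. The irreducible representation of $\mathfrak{sl}(2,\bC)$ is generated by the matrices $e$ and $f=e^T$, where
$$
e\,\epsilon_1=0,\qquad e\,\epsilon_{i+1}=e_i\,\epsilon_i,\qquad e_i=\sqrt{i(n-i)}.
$$
Note that $\tr(ef)=\nu_n$. Let $X^\dagger$ be the adjoint of $X$ for the symmetric bilinear form $(\epsilon_i,\epsilon_j)=(-1)^i\delta_{i+j,n+1}$. Duality acts on matrices by $\Theta(X)=-X^\dagger$. Up to signs, it reflects the entries in the antidiagonal. Its fixed algebra $\g=\mathfrak{so}(n,\bC)$ has rank $r$ and contains $e$ and $f$. As a module over $\mathfrak{sl}(2,\bC)$,
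$$
\g=V_1\oplus V_3\oplus\dots\oplus V_{n-2},\qquad \dim V_m=2m+1,
$$
and this sum is orthogonal for the Hilbert--Schmidt norm.

\subsection{Cusped hyperbolic manifolds}\label{cusps}
Let $H$ be a complete, oriented, non-compact hyperbolic 3-manifold of finite volume. We identify each cusp $c$ with $(\bR^2/\bZ^2)\times[0,\infty)$. The point $(x,y,t)$ is covered by the point of the upper half-space with horizontal coordinate $z=x+\tau_cy$ and height $\eta_c\exp t$, where $\Im\tau_c>0$. Let $\mu_c,\lambda_c$ be the loops in the directions $x,y$, and let $H_t$ be the compact manifold obtained by truncating all the cusps at level $t$. We use two known results.

\begin{theorem}[\cite{MFP}]\label{mfp}
The coefficients of the characteristic polynomials of the $\rho(\mu_c)$, other than the first and the last, are local coordinates on the $\SL(n,\bC)$-character variety of $H$ at the geometric representation. In particular the restriction $H^1(H;V_m)\to\bigoplus_cH^1(\mu_c;V_m)$ is injective for every $m\geq1$.
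\end{theorem}

The second statement is the injectivity of the differential of these coordinates, for some $n>m$.

\begin{theorem}[\cite{PP}]\label{pp}
Let $\rho_\theta:\pi_1(H)\to\SL(n,\bC)$ be a differentiable path. Suppose that $\rho_\theta(\mu_c)=\exp X_c$ and $\rho_\theta(\lambda_c)=\exp Y_c$ in some basis, where $X_c,Y_c\in\mathfrak{sl}(n,\bC)$ are upper triangular, and that these matrices and the basis are differentiable in $\theta$. Then
$$
\frac{d}{d\theta}\Vol(\rho_\theta)=\sum_c\tr\big(\Re Y_c\,\Im\dot X_c-\Re X_c\,\Im\dot Y_c\big).
$$
\end{theorem}

Let $E=\bigoplus E_m$ be the flat bundle with fibre $\g=\bigoplus V_m$ defined by the geometric representation. It carries the Hilbert--Schmidt norm of the natural Hermitian metric on the bundle of rank $n$, so that $|XY|\leq|X||Y|$. Over a cusp, $E$ has a trivialization in which the flat connection is $d_0=d+\ad(e)\,dz$ and the norm at level $t$ is
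$$
|X|_t^2=\sum_{i,j}(\eta_c\exp t)^{2(j-i)}|X_{ji}|^2.
$$
Thus the norm of a highest weight vector decreases with $t$, and that of a lowest weight vector increases. Our convention is that a flat connection $d+X\,dx+Y\,dy$ with constant coefficients has holonomy $\mu_c\mapsto\exp X$, $\lambda_c\mapsto\exp Y$. For a form $\alpha$ with values in $E$ we put $\|\alpha\|=\sup_{H_2}|\alpha|$.

\begin{lemma}\label{base}
For $s=(s_c)$ near $0$ there is a holomorphic family of flat $\SL(2,\bC)$-connections on $H$, inducing connections $d_s$ on $E$, such that over the cusp $c$
$$
d_s=d+\ad(e+s_cf)\,d\zeta,\qquad \zeta=x+\tau_c(s)y,
$$
where $\tau_c(s)$ is holomorphic and $\tau_c(0)=\tau_c$. On $E_m$, the difference $d_s-d_0$ is an operator of order zero whose norm over $H_2$ is at most $Cm|s|$, with $C$ depending only on $H$.
\end{lemma}

\Pf By Theorem \ref{mfp} for $n=2$, a lift of the holonomy lies in a holomorphic family $\rho_s$ with $\tr\rho_s(\mu_c)=\pm2\cosh\sqrt{s_c}$. The line $e+\bC f$ is transverse to the conjugacy class of $e$ in $\mathfrak{sl}(2,\bC)$, and its elements have one-dimensional centralizers. So the pair $\rho_s(\mu_c),\rho_s(\lambda_c)$ is conjugate, holomorphically in $s$, to $\pm\exp(e+s_cf)$, $\pm\exp(\tau_c(s)(e+s_cf))$. This identifies the bundles of $\rho_s$ and $\rho_0$ over the cusps. For small $s$ the identification extends over $H$, by a partition of unity followed by a normalization of the determinant. Finally, an element of $\mathfrak{sl}(2,\bC)$ of norm $1$ acts on $V_m$ with norm $O(m)$.
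\EPf

\section{Self-dual deformations in large rank}

In this section $C$ denotes a constant which may change from line to line. It may depend on $H$ and on the numbers $A,q,\varepsilon$ below, but never on $n$, $m$, $s$ or $u$.

\subsection{Matrices with prescribed eigenvalues}
We first show that any symmetric spectrum of size $\sqrt n$ comes from a matrix close to the line $e+\bC f$.

\begin{lemma}\label{spectrum}
Let $A>0$ and $q\geq1$. For $u\in\bC^r$ put $s=\nu_n^{-1}\sum u_i^2$. For all large $n=2r+1$ there is a polynomial map $a:\bC^r\to\g$, with lower triangular values and $a(0)=0$, such that $e+sf+a(u)$ has characteristic polynomial $Q(x)=x\prod(x^2-u_i^2)$. If $\max|u_i|\leq A\sqrt n$, then
$$
|s|\leq C/n,\qquad \sum_{i\leq j}q^{2(j-i)}|a(u)_{ji}|^2\leq C/n.
$$
\end{lemma}

\Pf The bound on $s$ is clear. Put $X=e+sf+s'f^3\in\g$. Then $\tr X^2=2\sum u_i^2$, the odd powers of $X$ have trace zero, and
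$$
\tr X^4=\tr(e+sf)^4+4s'\tr(e^3f^3).
$$
Choose $s'$ so that this equals $2\sum u_i^4$. As $\tr(e+sf)^4=O(n^3)$ and $\tr(e^3f^3)\geq n^7/C$, we have $s'=O(n^{-4})$. So $s'f^3$ satisfies the bound required of $a$.

Let $P_k$ be the characteristic polynomial of the upper left $k\times k$ block of $X$. By symmetry it is also that of the lower right block. Conjugation by a diagonal matrix changes $X$ into $n^{-1/2}e+n^{1/2}sf+n^{3/2}s'f^3$, which has operator norm $O(\sqrt n)$. The roots of $P_k$ are therefore $O(\sqrt n)$, and their sum is zero. The roots of $P_n$ and of $Q$ have the same first five power sums. Put $\varrho=n/(10q)$. Expanding logarithms in power sums, we obtain for $|x|\geq\varrho/2$ and large $n$
\begin{equation}\label{minors}
C^{-1}\leq|P_k(x)/x^k|\leq C,\qquad |1-Q(x)/P_n(x)|\leq Cn^{-2}.
\end{equation}
Write $P_n-Q=\sum_{k\leq2r}G_kx^k$. Cauchy's inequality gives $|G_k|\leq Cn^{-2}(\varrho/2)^{n-k}$.

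Next expand $x^l=\sum_{p\leq l}c_{lp}P_p(x)$ for $l\leq r$. The matrix $X$ vanishes above its first superdiagonal. By the Cayley--Hamilton theorem for its upper left block, the first row of $P_p(X)$ is $e_1\cdots e_p\,\epsilon_{p+1}^T$. Hence $(X^l)_{1,p+1}=e_1\cdots e_p\,c_{lp}$. By Cramer's rule, the entry $(1,p+1)$ of $(x-X)^{-1}$ is $e_1\cdots e_p\,P_{n-p-1}/P_n$. So
$$
c_{lp}=\frac1{2\pi i}\int_{|x|=\varrho}x^l\,\frac{P_{n-p-1}(x)}{P_n(x)}\,dx,
$$
and $|c_{lp}|\leq C\varrho^{l-p}$ by (\ref{minors}). Write each $x^k$ as $x^{\lfloor k/2\rfloor}x^{\lceil k/2\rceil}$ and expand both factors. We get
$$
P_n-Q=\sum_{0\leq p,p'\leq r}g_{pp'}P_pP_{p'},\qquad |g_{pp'}|\leq Cn^{-2}\varrho^{\,n-p-p'}.
$$

Let $b$ be a matrix whose entry $b_{ji}$ is zero unless $i\leq r+1\leq j$. The permutations which contribute to $\det(x-X-b)$ are products of cycles on disjoint intervals, and only one of these intervals contains $r+1$. Therefore
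\begin{equation}\label{affine}
\det(x-X-b)=P_n-\sum_{i\leq r+1\leq j}b_{ji}\,e_i\cdots e_{j-1}\,P_{i-1}P_{n-j}.
\end{equation}
This equals $Q$ for $b_{ji}=g_{i-1,n-j}/(e_i\cdots e_{j-1})$. For $l\leq r$ we have $e_l^2=e_{n-l}^2\geq ln/2$, and the geometric mean of $l,l+1,\dots,r$ is at least $(r!)^{1/r}\geq n/9$. So $e_i\cdots e_{j-1}\geq(n/5)^{j-i}$, and
$$
|b_{ji}|\leq Cn^{-1}(2q)^{-(j-i)}.
$$
There are at most $l+1$ non-zero entries with $j-i=l$. Hence $b$ satisfies the bound required of $a$, and so does $\Theta b$.

The matrix $X+\Theta b=\Theta(X+b)$ also has characteristic polynomial $Q$, and (\ref{affine}) is affine in $b$. We can therefore take $a=s'f^3+\frac12(b+\Theta b)$. The numbers $s,s',G_k,c_{lp}$ are polynomials in $u$, and $a(0)=0$.
\EPf

\subsection{The linear equation in a cusp}
Fix a cusp and put $D=\ad(e+s_cf)$. The space $V_m$ has an orthonormal weight basis $w_{-m},\dots,w_m$ in which $\ad(e)w_l=c_lw_{l+1}$ and $\ad(f)w_{l+1}=c_lw_l$, where $c_l^2=(m-l)(m+l+1)$. For $-m\leq l<m$ these coefficients are at least $1$, and the ratio of two consecutive ones lies in $[1/\sqrt2,\sqrt2]$. Define $k_0$ on $\g$ by $k_0w_{l+1}=w_l/c_l$ and $k_0w_{-m}=0$. Then $k_0$, $k_0\ad f$ and $(\ad f)k_0$ have norm at most $C$ for $|\cdot|_t$, $0\leq t\leq2$.

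Let $\pi_0^+$ and $\pi_0^-$ be the orthogonal projections of $\g$ on the spans of the highest and of the lowest weight vectors. For $|s|\leq1/C$ put
$$
k=k_0\big(1+s_c(\ad f)k_0\big)^{-1}=(1+s_ck_0\ad f)^{-1}k_0,
$$
\begin{align*}
\pi^-&=1-Dk=\pi_0^-\big(1+s_c(\ad f)k_0\big)^{-1},\\
\pi^+&=1-kD=(1+s_ck_0\ad f)^{-1}\pi_0^+.
\end{align*}
These operators have norm at most $C$. The image of $\pi^+$ has dimension $r$ and contains the centralizer $\ker D$, whose dimension is at least $r$. So the two spaces are equal, and $\pi^-D=D\pi^+=0$. The formulas also give, for $Z\in\g$,
\begin{equation}\label{monotone}
|\pi^-Z|_t\leq C|Z|_{t'},\qquad |\pi^+Z|_{t'}\leq C|Z|_t\qquad(0\leq t\leq t'\leq2).
\end{equation}

\begin{definition}
A smooth 2-form $F$ on $H$ with values in $E$ is \emph{admissible} if, in each cusp, it equals $F_c\,dx\wedge dy$ for $t\geq2$, with $F_c\in\g$ constant. A smooth 1-form is \emph{admissible} if it equals $Z_c\,dy$ for $t\geq2$, with $Z_c\in\g$ constant. For an admissible 2-form we put
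$$
O_s(F)=\|d_sF\|+\max_c|\pi^-F_c|_2 .
$$
\end{definition}

\begin{lemma}\label{cusp}
For $|s|\leq1/C$ there is a linear operator $\kappa$, holomorphic in $s$, which sends an admissible 2-form $F$ to an admissible 1-form defined over the cusps, such that for $0\leq t\leq2$
$$
|\kappa F|\leq C\|F\|,\qquad |F-d_s\kappa F|\leq C\,O_s(F).
$$
\end{lemma}

\Pf Write $F=F^0+\bar F$, where $\bar F$ is the average of $F$ over the translations in $x$ and $y$. Averaging commutes with $d_s$.

The complex vector field $W=\partial_y-\tau_c(s)\partial_x$ satisfies $d\zeta(W)=0$. Hence $d_s\iota_W+\iota_Wd_s$ is the derivative $\partial_W$ of the coefficients. This is a scalar Cauchy--Riemann operator on the torus. On functions of mean zero, its inverse is the convolution with a scalar kernel of bounded $L^1$ norm. The operator $I=\partial_W^{-1}\iota_W$ is thus bounded, and $F^0-d_sIF^0=Id_sF^0$. Moreover $IF^0=0$ for $t\geq2$.

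Now write $\bar F=P\,d\zeta\wedge dy+dt\wedge(Q\,d\zeta+S\,dy)$, where $P,Q,S$ are functions of $t$. For $t\geq2$ we have $P=F_c$ and $Q=S=0$. Also
$$
d_s\bar F=U\,dt\wedge d\zeta\wedge dy,\qquad U=P'-DS.
$$
Put
$$
\omega=-kQ\,dt-\Big(\int_t^2\pi^-Q\Big)d\zeta+\Big(kP+\int_0^t\pi^+S\Big)dy.
$$
This form is admissible, and $|\omega|\leq C\|F\|$ by (\ref{monotone}). The identities $Dk=1-\pi^-$ and $kD=1-\pi^+$ give
$$
\bar F-d_s\omega=\pi^-P\,d\zeta\wedge dy-kU\,dt\wedge dy.
$$
Since $\pi^-D=0$, we have $\pi^-P(t)=\pi^-F_c-\int_t^2\pi^-U$. By (\ref{monotone}) again, $\bar F-d_s\omega$ is bounded by $C\,O_s(F)$. Take $\kappa F=IF^0+\omega$.
\EPf

\subsection{The linear equation in the compact part}

\begin{lemma}\label{interior}
Let $\varepsilon>0$. There is a linear operator $\cT$, independent of $s$, from smooth 2-forms supported in $H_1$ to admissible 1-forms, such that
$$
\|\cT\alpha\|\leq C\|\alpha\|,\qquad \|\alpha-d_s\cT\alpha\|\leq(\varepsilon+C|s|\sqrt n)\|\alpha\|+C\|d_s\alpha\|.
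$$
\end{lemma}

\Pf We construct an operator $\cT_m$ on each $E_m$ with
\begin{equation}\label{Tm}
\|\cT_m\alpha\|\leq\frac Cm\|\alpha\|,\qquad \|\alpha-d_0\cT_m\alpha\|\leq\varepsilon_m\|\alpha\|+\frac Cm\|d_0\alpha\|,
\end{equation}
where $\sum_m\varepsilon_m^2\leq\varepsilon^2$. This suffices. Indeed, by Lemma \ref{base} the second inequality remains true with $d_s$ in place of $d_0$ and $\varepsilon_m+C|s|$ in place of $\varepsilon_m$. The components of a form with values in $E$ satisfy $\|\alpha_m\|\leq\|\alpha\|\leq(\sum\|\alpha_m\|^2)^{1/2}$, and there are fewer than $n$ of them. So $\cT=\bigoplus\cT_m$ has the stated properties.

\smallskip
Case (I): $m$ large. We work on $\mathbb H^3$. Write $d_0=d_\nabla+\phi\wedge$, where $\nabla$ is the homogeneous unitary connection on $E_m$ and $\phi$ is a parallel 1-form with values in Hermitian endomorphisms. In an orthonormal frame $\sum\phi_i^2=m(m+1)$, while the commutators $[\phi_i,\phi_j]$ and the curvature of $\nabla$ are $O(m)$. Let $\Delta=d_0d_0^*+d_0^*d_0$. The mixed terms cancel because $\phi$ is parallel, and we get the formula of \cite{MM} in the form
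$$
\Delta=\nabla^*\nabla+m(m+1)+\mathcal R,
$$
where $\mathcal R$ is a Hermitian endomorphism of norm $O(m)$.

Let $\mathcal L=\operatorname{div}\operatorname{grad}$ be the scalar Laplacian. If $m$ is large and $\Delta\psi=\alpha$, then
$$
\tfrac12\mathcal L|\psi|^2\geq\tfrac12m^2|\psi|^2-|\alpha||\psi|.
$$
Suppose that $\alpha$ is smooth and bounded. Solving Dirichlet problems on larger and larger balls and using the maximum principle, we find a solution with $|\psi|\leq2m^{-2}\sup|\alpha|$. It is the only bounded solution. To see this, suppose $\Delta\psi=0$ and compare $|\psi|^2$ with small multiples of the function $\cosh d(o,\cdot)$, on which $\mathcal L$ acts by $3$. We write $\psi=\Delta^{-1}\alpha$.

In a unitary frame invariant under the translations and dilations of the half-space, the connection form of $\nabla$ has constant coefficients of size $O(m)$. So the components of $\psi$ and their first derivatives $\partial\psi$ satisfy
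$$
|\mathcal L\psi|\leq C\big(m|\partial\psi|+m^2|\psi|+|\alpha|\big).
$$
The interior gradient estimate on balls of radius $\varrho\leq1$ gives
$$
\sup|\partial\psi|\leq C\big(\varrho^{-1}\sup|\psi|+\varrho\sup|\mathcal L\psi|\big).
$$
Its constant does not depend on the rank, since it can be applied to the scalar product of $\psi$ with any unit vector. The left side is finite by elliptic regularity and homogeneity. Taking for $\varrho$ a small multiple of $1/m$, we find that $d_0\psi$ and $d_0^*\psi$ are bounded by $Cm^{-1}\sup|\alpha|$.

By uniqueness, $\Delta^{-1}$ descends to $H$, and it commutes with $d_0$ on forms supported in $H_1$. Let $\chi_1$ be a smooth function equal to $1$ on $H_1$ and to $0$ for $t\geq2$. Put $\cT_m=\chi_1d_0^*\Delta^{-1}$. Then
$$
\alpha-d_0\cT_m\alpha=\chi_1d_0^*\Delta^{-1}d_0\alpha-d\chi_1\wedge d_0^*\Delta^{-1}\alpha.
$$
This proves (\ref{Tm}) with $\varepsilon_m=C_1/m$, where $C_1$ depends only on $H$. We use these operators for $m\geq m_0$, with $m_0$ so large that $\sum_{m\geq m_0}\varepsilon_m^2\leq\varepsilon^2$.

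\smallskip
Case (II): $m<m_0$. There are finitely many such $m$, so no uniformity is needed. We obtain (\ref{Tm}) with $\varepsilon_m=0$.

The form $w_m\,dy$ is closed on the torus of $\partial H_2$ in the cusp $c$. Its coboundary in $H^2(H_2,\partial H_2;E_m)$ pairs with a class $\omega\in H^1(H;E_m)$ to give $\pm\int_{\mu_c}\tr(w_m\omega)$. Since $w_m$ spans the invariants of $\mu_c$, this number vanishes only if $\omega$ restricts to zero on $\mu_c$. By Theorem \ref{mfp} and Poincar\'e duality, these coboundaries span $H^2(H_2,\partial H_2;E_m)$.

Hodge theory on $H_2$ with relative boundary conditions gives
$$
\alpha=d_0d_0^*G\alpha+d_0^*Gd_0\alpha+\Pi\alpha,
$$
where $G$ is the Green operator and $\Pi$ is the harmonic projection. The operators $d_0^*G$ and $\Pi$ are bounded for the supremum norm, and their values restrict to zero on $\partial H_2$. By the previous paragraph we can choose, linearly on the finite-dimensional image of $\Pi$, a primitive $\sigma\Pi\alpha$ of $\Pi\alpha$ which restricts to a constant multiple of $w_m\,dy$ on each boundary torus.

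Let $\varphi:H\to H_2$ be a smooth map which changes only $t$, is monotone in $t$, is the identity on $H_{3/2}$, and sends $\{t\geq2\}$ to $\{t=2\}$. It preserves the flat connection. The operator $\cT_m=\varphi^*(d_0^*G+\sigma\Pi)$ satisfies (\ref{Tm}).
\EPf

\begin{proposition}\label{linear}
For $|s|\leq1/(C\sqrt n)$ there is a linear operator $\cK$, holomorphic in $s$, from admissible 2-forms to admissible 1-forms, such that
$$
\|\cK F\|\leq C\|F\|,\qquad \|F-d_s\cK F\|\leq\tfrac14\|F\|+C\,O_s(F).
$$
\end{proposition}

\Pf Let $\chi$ be a smooth function which vanishes near $H_0$, depends only on $t$, and equals $1$ for $t\geq1$. Put $R=F-d_s\kappa F$ over the cusps, and $\alpha=(1-\chi)F-d\chi\wedge\kappa F$. Then $\alpha$ is supported in $H_1$, and $\|\alpha\|\leq C_2\|F\|$ with $C_2$ depending only on $H$. Moreover
$$
F=d_s(\chi\kappa F)+\chi R+\alpha,\qquad d_s\alpha=(1-\chi)d_sF-d\chi\wedge R.
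$$
Take $\varepsilon=1/(8C_2)$ and $\cK F=\chi\kappa F+\cT\alpha$. The estimates follow from Lemmas \ref{cusp} and \ref{interior}.
\EPf

\subsection{The uniform deformation theorem}

\begin{theorem}\label{uniform}
Let $H$ be a cusped hyperbolic 3-manifold as in Section \ref{cusps}, and let $A>0$. There is a constant $C$ with the following property. For all large $n=2r+1$ there are representations $\rho_u:\pi_1(H)\to\SO(n,\bC)$ and numbers $v_{c,i}$, depending holomorphically on
$$
u=(u_{c,i}),\qquad |u_{c,i}|<A\sqrt n\qquad(c\text{ a cusp},\ 1\leq i\leq r),
$$
such that $\rho_0$ is the geometric representation and:
\begin{enumerate}
\item $\rho_u(\mu_c)=\exp X_c$ and $\rho_u(\lambda_c)=\exp Y_c$, where $X_c,Y_c\in\g$ commute and $X_c$ has a cyclic vector. In a basis holomorphic in $u$, these matrices are upper triangular with diagonals
$$
(u_{c,1},\dots,u_{c,r},0,-u_{c,r},\dots,-u_{c,1}),\quad (v_{c,1},\dots,v_{c,r},0,-v_{c,r},\dots,-v_{c,1}).
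$$
\item $|v_{c,i}-\tau_cu_{c,i}|\leq C/\sqrt n$.
\item $\big|\Vol(\rho_u)-\nu_n\Vol(H)+\sum_{c,i}\Im\tau_c\,|u_{c,i}|^2\big|\leq Cn$.
\end{enumerate}
\end{theorem}

\Pf Apply Lemma \ref{spectrum} at each cusp, with $q\geq\eta_c\exp2$. We obtain matrices $X_c=e+s_cf+a_c$ with the required eigenvalues, where $|s_c|\leq C/n$ and $|a_c|_t\leq Cn^{-1/2}$ for $0\leq t\leq2$. For large $n$, Proposition \ref{linear} applies to $s=(s_c)$.

We first claim that
\begin{equation}\label{transverse}
\big|\pi^-[X_c,Z]\big|_2\leq Cn^{-1/2}\,\big|[X_c,Z]\big|_2\qquad\text{for all }Z\in\g.
\end{equation}
The operator $B=1+k\ad a_c$ has a bounded inverse, and $k[X_c,Z]=BZ-\pi^+Z$. So the centralizer of $X_c$ is contained in $B^{-1}(\operatorname{im}\pi^+)$. Its dimension is at least $r$, so the two spaces are equal. It follows that
$$
Z_1=Z-B^{-1}\pi^+Z=B^{-1}k[X_c,Z]
$$
satisfies $[X_c,Z_1]=[X_c,Z]$ and $|Z_1|_2\leq C|[X_c,Z]|_2$. Since $\pi^-D=0$, we have $\pi^-[X_c,Z_1]=\pi^-[a_c,Z_1]$. This proves (\ref{transverse}).

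We now construct connections $d_s+\omega_l$, with curvature $F_l=d_s\omega_l+\omega_l\wedge\omega_l$, by
$$
\omega_0=\chi\,a_c\,d\zeta\ \text{ in the cusp }c,\qquad \omega_{l+1}=\omega_l-\cK F_l,
$$
where $\omega_0$ is extended by zero. Then $F_0=d\chi\wedge a_c\,d\zeta$, so $\|\omega_0\|$ and $\|F_0\|$ are $O(n^{-1/2})$. For $t\geq2$ the connection form of $d_s+\omega_l$ is $X_c\,d\zeta+Z_{c,l}\,dy$, with $Z_{c,l}$ constant. Hence $F_l$ is admissible, with $(F_l)_c=[X_c,Z_{c,l}]$. The Bianchi identity $d_sF_l=-[\omega_l,F_l]$ and (\ref{transverse}) give
$$
O_s(F_l)\leq C(\|\omega_l\|+n^{-1/2})\|F_l\|.
$$
From $F_{l+1}=(F_l-d_s\cK F_l)-[\omega_l,\cK F_l]+\cK F_l\wedge\cK F_l$ we deduce
$$
\|F_{l+1}\|\leq\Big(\tfrac14+C\big(\|\omega_l\|+\|F_l\|+n^{-1/2}\big)\Big)\|F_l\|.
$$
Also $\|\omega_{l+1}-\omega_l\|\leq C\|F_l\|$. For large $n$, induction gives $\|F_l\|\leq2^{-l}\|F_0\|$ and $\|\omega_l\|\leq Cn^{-1/2}$ for all $l$.

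Thus the connections converge uniformly on $H_2$, and their curvatures tend uniformly to zero. Their holonomies along any smooth loop converge, and the limit depends only on the homotopy class of the loop. This defines $\rho_u$. Every step is holomorphic in $u$, and so is the uniform limit. For $u=0$ all the $\omega_l$ vanish, so $\rho_0$ is geometric.

The limit $Z_c$ of $Z_{c,l}$ commutes with $X_c$, and $|Z_c|_2\leq Cn^{-1/2}$. Up to the parallel transport from the base point, the peripheral holonomy is given by $X_c$ and $Y_c=\tau_c(s)X_c+Z_c$. The vector $\epsilon_n$ is cyclic for $X_c$. If $x_1,\dots,x_n$ are the eigenvalues in the order of (1), then $X_c$ is upper triangular in the basis $\prod_{i>j}(X_c-x_i)\epsilon_n$, $1\leq j\leq n$. The matrix $Y_c$ is a polynomial in $X_c$, and the polynomial can be taken odd because $\Theta$ fixes both matrices. This proves (1). The eigenvalues of $Z_c$ are bounded by $|Z_c|_2$, and $|\tau_c(s)-\tau_c|\leq C/n$. This proves (2).

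For (3), carry out the construction with $2A$ in place of $A$. By (2) and Cauchy's inequality, the function $\theta\mapsto v_{c,i}(\theta u)-\theta\tau_cu_{c,i}$ and its derivative are $O(n^{-1/2})$ on $[0,1]$. Theorem \ref{pp} gives
$$
\frac d{d\theta}\Vol(\rho_{\theta u})=-2\theta\sum_{c,i}\Im\tau_c\,|u_{c,i}|^2+O(n).
$$
Integrating from $0$ to $1$ gives (3).
\EPf

\section{Gluing along tori and the simplicial volume}

Until Theorem \ref{main}, $M$ is irreducible and has at least one hyperbolic piece, and every component of $\partial M$ is an incompressible torus lying in a hyperbolic piece. Let $N$ be a regular neighbourhood of the union of the JSJ tori and the Seifert pieces. Each component of $N$ has non-empty boundary, and is either $T^2\times[0,1]$ or a graph manifold. The components of $M\setminus N$ are the hyperbolic pieces.

\subsection{Representations of graph manifolds}
The cup product is a symplectic form on $H^1(\partial N;\bR)$, and hence on $H^1(\partial N;\bR)^d$. For a component $T$ of $\partial N$, let $p_{T,i}$ be the projection of the $i$-th factor to $H^1(T;\bR)$. A class $\xi\in H^1(T;\bC)$ defines a character $\exp\xi$ of $\pi_1(T)$.

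\begin{definition}\label{flexible}
An oriented 3-manifold $N$ bounded by tori is \emph{flexible in rank $d$} if there are a Lagrangian subspace $L\subset H^1(\partial N;\bR)^d$ and a finite, possibly empty, union $\Sigma$ of proper subspaces of $L$ such that:
\begin{enumerate}
\item[(a)] each $p_{T,i}:L\to H^1(T;\bR)$ is surjective;
\item[(b)] $p_{T,i}\neq\pm p_{T,j}$ on $L$ for $i\neq j$;
\item[(c)] if $\xi\in L_\bC$ and $\Re\xi\notin\Sigma$, then $N$ carries a flat complex vector bundle of rank $d$ whose holonomy on each boundary torus $T$ is $\bigoplus_i\exp(p_{T,i}\xi)$.
\end{enumerate}
\end{definition}

We build such bundles from blocks of rank $3$.

\begin{lemma}\label{orbifold}
Let $\mathcal O$ be a compact connected orientable 2-orbifold with non-empty boundary and negative Euler characteristic. Assign to each boundary circle a conjugacy class of $\SL(3,\bC)$ with distinct eigenvalues. Then some representation $\pi_1^{orb}(\mathcal O)\to\SL(3,\bC)$ has these boundary holonomies.
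\end{lemma}

\Pf Call a class \emph{regular} if its eigenvalues are distinct. Sourour \cite{Sou} proved that a non-scalar invertible matrix is a product of two matrices with arbitrarily prescribed eigenvalues, subject only to the condition on the determinant. So the product of two regular classes contains every non-scalar element of $\SL(3,\bC)$. A non-empty product of non-central classes contains a non-scalar element. Hence a product of at least three non-central classes, two of which are regular, contains $1$.

The group is defined by $\prod[a_i,b_i]\prod q_j\prod c_l=1$ and $q_j^{p_j}=1$, where the $c_l$ are the boundary circles. Every diagonal element of $\SL(3,\bC)$ is a commutator of a diagonal matrix and a cyclic permutation. We may therefore assign a regular class to each commutator. If $p_j\geq3$, assign to $q_j$ the regular class of $\diag(1,\zeta,\zeta^{-1})$, with $\zeta$ of order $p_j$. If $p_j=2$, assign to it the class of $\diag(1,-1,-1)$.

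The first paragraph now settles all but two cases. One is the torus with one hole and no cone point, where the boundary holonomy is a commutator. The other is a disc with at least three cone points, all of order $2$. There we replace two of the cone points by the regular class of $\diag(1,2,1/2)$, which is a product of two involutions of determinant $1$.
\EPf

\begin{proposition}\label{graph}
The manifold $N$ is flexible in some rank $d$.
\end{proposition}

\Pf Taking direct sums, flexibility in rank $d$ implies flexibility in every rank divisible by $d$. So we may assume that $N$ is connected. The manifold $T^2\times[0,1]$ is flexible in rank $1$, with $L$ the diagonal and $\Sigma$ empty. There are two other cases.

\smallskip
Case (I): $N$ is cut along tori into Seifert pieces $S_v$ with orientable bases of negative Euler characteristic, and the fibres $\gamma_v$ on the two sides of each cutting torus are not parallel.

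Let $\mathcal E$ be the set of cutting tori. We regard them as the edges of a graph and orient each of them, from $o(T)$ to $t(T)$. Let $G=(\bZ/6\bZ)^{\mathcal E\times\{1,2,3\}}$, with standard generators $g_{T,i}$, and put $d=3|G|$. For each cutting torus and each boundary torus $T$ we introduce unknowns
$$
\xi_{T,a,i}\in H^1(T;\bR),\qquad a\in G,\quad i=1,2,3.
$$
A \emph{block} is a pair $(v,a)$ with $a\in G$. If $T\subset\partial N$ lies in $S_v$, we assign $\xi_{T,a,i}$ to the block $(v,a)$. If $T\in\mathcal E$, we assign it to $(o(T),a)$ on one side of $T$ and to $(t(T),a+g_{T,i})$ on the other. Each block $(v,a)$ then has three classes $\xi_{l,1},\xi_{l,2},\xi_{l,3}$ on each boundary component $T_l$ of $S_v$.

Choose $c_l\in H_1(T_l;\bQ)$ with $\gamma_v\cdot c_l=1$ and $\sum c_l=0$ in $H_1(S_v;\bQ)$. The image of $H^1(S_v;\bR)$ in $\bigoplus H^1(T_l;\bR)$ consists of the families which take a common value on the fibre and whose values on the $c_l$ have sum zero. On each block we impose
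\begin{equation}\label{block}
\xi_{l,i}(\gamma_v)\text{ is a number $\phi_v(a)$ independent of $l,i$},\qquad \sum_{l,i}\xi_{l,i}(c_l)=0.
\end{equation}
These equations define an isotropic subspace of half dimension in $\bigoplus_lH^1(T_l;\bR)^3$. Let $\widetilde L$ be the space of solutions of all the equations, and let $L$ be its image in $H^1(\partial N;\bR)^d$. The two sides of a cutting torus have opposite orientations. So $L$ is a symplectic reduction of a Lagrangian subspace, and it is Lagrangian.

On a torus $T_l\subset\partial N$ we may change the three values $\xi_{l,i}(c_l)$ of one block by any numbers of sum zero, leaving everything else fixed. This gives a strong form of (b):
\begin{enumerate}
\item[(b$'$)] for any two different projections $p,p'$ among the $p_{T,i}$, on the same torus or not, some element of $L$ is killed by $p'$ and not by $p$.
\end{enumerate}

On a cutting torus between $S_v$ and $S_w$ we have $c_l=\alpha_l\gamma_v+\beta_l\gamma_w$ with $\beta_l\neq0$. The classes on this torus are determined by the functions $\phi_v$ and $\phi_w$. If $S_v$ meets $\partial N$, the second equation of (\ref{block}) can be solved for any choice of these functions. Otherwise it reads
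\begin{equation}\label{inner}
3\Big(\sum_l\alpha_l\Big)\phi_v(a)+\sum_l\beta_l\sum_{i=1}^3\phi_{w(l)}(a\pm g_{T_l,i})=0,
\end{equation}
where $w(l)$ is the piece across $T_l$ and the sign depends on the side of $T_l$.

Fix a vertex $v_0$, and a shortest path $v_0,\dots,v_h$ to a piece meeting $\partial N$. Let $\omega$ be a primitive cube root of unity. Define a character $\theta$ of $G$ by giving it on $(g_{T,1},g_{T,2},g_{T,3})$ the values $(1,-1,\omega)$ if $T$ is on the path, and $(1,\omega,\omega^2)$ if it is not. We look for a complex solution $\phi_v(a)=z_v\theta(a)$, with $z_v=0$ off the path. The edges off the path contribute zero to the second sum in (\ref{inner}). So only the equations at $v_0,\dots,v_{h-1}$ remain, and the one at $v_j$ determines $z_{v_{j+1}}$ from the preceding values. We thus find a solution with $z_{v_0}=1$.

As $v_0$ was arbitrary, the linear forms $\phi_v(a)$ and $\phi_v(a\pm g_{T,i})-\phi_v(a\pm g_{T,j})$, $i\neq j$, are non-zero on $\widetilde L$. Together with the free changes on $\partial N$, this proves (a). It also shows that, in each block, the real linear forms
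$$
\xi_{l,i}(c_l)-\xi_{l,j}(c_l),\qquad i\neq j,
$$
are non-zero on $\widetilde L$. Let $\Sigma\subset L$ be the union of the kernels of those among them which factor through $L$.

Let $\xi\in L_\bC$ with $\Re\xi\notin\Sigma$. On a generic lift of $\xi$ to $\widetilde L_\bC$, all these forms have non-zero real part. Consider a block. By (\ref{block}) there is $\psi\in H^1(S_v;\bC)$ which restricts to $\frac13\sum_i\xi_{l,i}$ on each $T_l$. The representation $\bigoplus_i\exp(\xi_{l,i}-\psi)$ of $\pi_1(T_l)$ kills the fibre and has determinant $1$. Its eigenvalues on the boundary circle of the base have distinct moduli. By Lemma \ref{orbifold} these representations extend over $S_v$. Tensoring with $\exp\psi$ gives a flat bundle of rank $3$ on $S_v$ with boundary holonomies $\bigoplus_i\exp\xi_{l,i}$. Now take the direct sum over $a\in G$. The bundles on the two sides of each cutting torus are isomorphic, so they can be glued. This proves (c).

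\smallskip
Case (II): some piece fibres over a non-orientable base. Every Seifert piece has a base of negative Euler characteristic, except the twisted interval bundle $J$ over the Klein bottle. We fibre $J$ over the M\"obius band. The corresponding double cover is $T^2\times[0,1]$. Its deck transformation induces an involution $\iota\neq\pm1$ of $H_1(\partial J;\bQ)$, whose eigenlines are the fibres of the two Seifert fibrations of $J$.

The double covers which orient the bases of the pieces are trivial over all the tori. So they can be glued to a double cover $\widehat N\to N$ which is trivial over $\partial N$. Then $H^1(\partial\widehat N;\bR)^d=H^1(\partial N;\bR)^{2d}$. By taking direct images of flat bundles, properties (a) and (c) pass from $\widehat N$ in rank $d$ to $N$ in rank $2d$.

If $N=J$, then $\widehat N=T^2\times[0,1]$, and (b) holds for $N$ because $\iota\neq\pm1$. Otherwise each copy of $J$ is adjacent to a piece whose base has negative Euler characteristic. By minimality of the JSJ decomposition, the fibre $\gamma$ of that piece is not an eigenvector of $\iota$. We collapse the copy of $T^2\times[0,1]$ over $J$ to a cutting torus. The fibres on its two sides are $\gamma$ and $\iota\gamma$, which are not parallel. So Case (I) applies to $\widehat N$, and (b$'$) for $\widehat N$ gives (b) for $N$.
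\EPf

\subsection{Consistency relations along the tori}
Suppose that $N$ is not empty. Fix $d$, $L$ and $\Sigma$ as in Definition \ref{flexible}, and put $\cV=H^1(\partial N;\bR)$, $\cV_\bZ=H^1(\partial N;\bZ)$. Each component $T$ of $\partial N$ is a cusp torus of a hyperbolic piece, which we orient as a submanifold of $M$. Let
$$
\Lambda=\bigoplus_T\bC\,dz_T\subset\cV_\bC,\qquad dz_T=dx+\tau_T\,dy .
$$
The real part is an isomorphism of real vector spaces $\Lambda\to\cV$. For $u=\sum u_T\,dz_T$, the cup product of $\Re u$ and $\Im u$ is $\pm\sum\Im\tau_T\,|u_T|^2$, where the sign is the same for all the tori. Since $L$ is isotropic, $\Lambda^d\cap L_\bC=0$. Counting dimensions, we get
$$
\cV_\bC^d=\Lambda^d\oplus L_\bC .
$$
Let $\pr$ be the projection on $\Lambda^d$.

\begin{proposition}\label{gluing}
Let $A,\delta>0$, $r=dk$ and $n=2r+1$. Let $u^0=(u^0_{T,i})\in\Lambda^r$ consist of $k$ elements of $\pr(2\pi i\cV_\bZ^d)\subset\Lambda^d$. Assume that:
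\begin{enumerate}
\item $|u^0_{T,i}|\leq A\sqrt n$ for all $T$ and $i$;
\item the real parts of the $k$ elements are at distance at least $\delta$ from $\Sigma$;
\item for each $T$, the $n$ numbers $0,\pm u^0_{T,i}$ are at distance at least $\delta$ from each other.
\end{enumerate}
If $n$ is large in terms of $M,A,\delta$, there is a representation $\rho:\pi_1(M)\to\SO(n,\bC)$ with
$$
\Vol(\rho)=\nu_n\Vol(M)-\sum_{T,i}\Im\tau_T\,|u^0_{T,i}|^2+O(n).
$$
It sends $\mu_c$ to a regular unipotent element for each component $c$ of $\partial M$.
\end{proposition}

\Pf Apply Theorem \ref{uniform}, with $A+1$ in place of $A$, to every hyperbolic piece. We set the parameters of the cusps in $\partial M$ equal to zero, so that $X_c$ is regular nilpotent there. The remaining parameters form an element $u\in\Lambda^r$. By part (2) of that theorem,
$$
\xi(u)=(u_{T,i}\,dx+v_{T,i}\,dy)_{T,i}=u+\epsilon(u)\in\cV_\bC^r,
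$$
where every coordinate of $\epsilon(u)$ is $O(n^{-1/2})$. Let $\pr$ act on each of the $k$ factors $\cV^d_\bC$. For large $n$, the continuous map $u\mapsto u^0-\pr\epsilon(u)$ sends the closed polydisc of radius $1$ about $u^0$ into itself. By Brouwer's theorem it has a fixed point $u$. At this point
$$
\pr\xi(u)=u^0,\qquad |u_{T,i}-u^0_{T,i}|\leq Cn^{-1/2}.
$$

Write $u^0=\pr(2\pi i\lambda)$ with $\lambda\in\cV_\bZ^r$. Then $\xi(u)-2\pi i\lambda\in L_\bC^k$. Its real part is $\Re u^0+O(n^{-1/2})$, so by (2) none of its $k$ components has real part in $\Sigma$. By property (c), $N$ carries a flat bundle $\sigma$ of rank $r$ whose holonomy on $T$ is $\bigoplus_i\exp\xi(u)_{T,i}$. The self-dual bundle $\sigma\oplus\sigma^*\oplus\bC$ has structure group $\SO(n,\bC)$.

On the hyperbolic side of $T$, the matrix $X_T$ has distinct eigenvalues by (3). So on both sides of $T$ there is a basis of eigenvectors with characters $\exp(\pm\xi(u)_{T,i})$ and $1$, in which the quadratic form is a sum of $r$ standard hyperbolic planes and a square. The two representations of $\pi_1(T)$ are therefore conjugate in $\mathrm O(n,\bC)$, and also in $\SO(n,\bC)$ because $n$ is odd. Gluing gives $\rho$.

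The components of $N$ have simplicial volume zero, so by (\ref{MW}) they contribute nothing to $\Vol(\rho)$. The formula follows from additivity and Theorem \ref{uniform} (3).
\EPf

\begin{proposition}\label{irreducible}
There are $d$ and $C$ such that, for all large $n\equiv1\pmod{2d}$, some representation $\rho:\pi_1(M)\to\SO(n,\bC)$ satisfies $\Vol(\rho)\geq\nu_n\Vol(M)-Cn^2$ and sends $\mu_c$ to a regular unipotent element for each component $c$ of $\partial M$.
\end{proposition}

\Pf If $N$ is empty, take the geometric representation. Otherwise it suffices to find, for every $k$, an element $u^0$ as in Proposition \ref{gluing}, with $A$ and $\delta$ independent of $k$.

For $y\in\cV^d$ we have $iy-\pr(iy)\in L_\bC$, so $\Re\pr(iy)\in L$. Conversely, given $x\in L$, choose $y$ with $x+iy\in\Lambda^d$. Then $\pr(iy)=x+iy$. So the group $\Re\pr(2\pi i\cV_\bZ^d)$ spans $L$, and it contains a lattice $\Gamma$ of $L$. Put $\ell=\dim L$.

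Enlarge $\Sigma$ by the kernels of the maps $p_{T,i}$ and $p_{T,i}\pm p_{T,j}$, $i\neq j$. These are proper subspaces by (a) and (b). We choose $x^1,\dots,x^k\in\Gamma$ one after another in the ball of radius $\varrho$. We require that $x^l$ be at distance at least $1$ from $\Sigma$, and that
$$
|p_{T,i}x^l\pm p_{T,j}x^{l'}|\geq1\qquad\text{for all $l'<l$ and all $T,i,j$.}
$$
The ball contains at least $\varrho^\ell/C$ lattice points. The first condition excludes at most $C\varrho^{\ell-1}$ of them. By (a), the second excludes only points at bounded distance from $O(k)$ affine subspaces of codimension $2$, that is, at most $Ck\varrho^{\ell-2}$ points. So the choice is possible when $\varrho$ is a large fixed multiple of $\sqrt k$. The element $u^0\in\Lambda^r$ with real part $(x^1,\dots,x^k)$ has the required properties.
\EPf

We can now prove the main theorem.

\begin{theorem}\label{main}
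Let $M$ be any closed connected oriented 3-manifold. There is a constant $C$ such that for every $n\geq2$
$$
\nu_n\,v_3\|M\|-Cn^2\ \leq\ \Vol_n(M)\ \leq\ \nu_n\,v_3\|M\|.
$$
The lower bound holds already for representations into $\SO(n,\bC)$. In particular
$$
v_3\|M\|=\lim_{n\to\infty}\frac{6}{n^3}\Vol_n(M).
$$
\end{theorem}

\Pf The upper bound is (\ref{MW}). Write $M$ as a connected sum of prime manifolds. Proposition \ref{irreducible} applies to each summand of positive simplicial volume, and we may use the same $d$ for all of them. On the other summands take the trivial representation. By additivity, this proves the lower bound for all large $n\equiv1\pmod{2d}$.

For any other large $n$, take the largest $n'<n$ in this progression and add a trivial representation of dimension $n-n'$. By Theorem \ref{bbi} the volume does not change, and $\nu_n-\nu_{n'}\leq dn^2$. The finitely many remaining values of $n$ are absorbed in $C$.
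\EPf

\subsection{Remark}
The theorem also holds for an irreducible manifold bounded by incompressible tori, with no condition on the boundary holonomy. Apply it to the double and restrict to the half which carries the larger volume. If that half has the opposite orientation, take the complex conjugate.

\section{Applications}

\subsection{Manifolds whose pieces are all hyperbolic}
Let $T$ be a JSJ torus with hyperbolic pieces on both sides. In a common basis of $H_1(T;\bZ)$ the two cusp shapes are $\tau$ and $\bar\sigma$, with $\tau,\sigma$ in the upper half-plane. Let $d_T$ be the hyperbolic distance from $\tau$ to $\sigma$. It does not depend on the basis.

\begin{theorem}\label{explicit}
Let $M$ be a closed oriented irreducible 3-manifold with non-trivial JSJ decomposition, all of whose pieces are hyperbolic. Then $\Vol_n(M)<\nu_n\Vol(M)$ for every $n\geq2$. For all large odd $n$ there is $\rho:\pi_1(M)\to\SO(n,\bC)$ with
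$$
\Vol(\rho)=\nu_n\Vol(M)-\frac{\pi n^2}{2}\sum_T\frac1{\cosh(d_T/2)}+O(n^{3/2}),
$$
where the sum is over the JSJ tori.
\end{theorem}

\Pf A representation of volume $\nu_n\Vol(M)$ would be geometric on every piece. Its restriction to a JSJ torus would then be unipotent, and the ratio of the logarithms of the two generators would equal both $\tau$ and $\bar\sigma$. This is impossible.

Here $N$ is a union of products, $d=1$ and $\Sigma$ is empty. At a JSJ torus, the group $\pr(2\pi i\cV_\bZ)$ consists of the pairs $u,u'$ such that $u(1,\tau)-u'(1,\bar\sigma)=2\pi i(a,b)$ with $a,b\in\bZ$. That is,
$$
u=2\pi i\,\frac{b-\bar\sigma a}{\tau-\bar\sigma},\qquad u'=2\pi i\,\frac{b-\tau a}{\tau-\bar\sigma}.
$$
Since $|\tau-\bar\sigma|^2=4\,\Im\tau\,\Im\sigma\cosh^2(d_T/2)$, we have
$$
\Im\tau\,|u|^2+\Im\sigma\,|u'|^2=\frac{\pi^2}{\cosh^2(d_T/2)}\Big(\frac{|b-\sigma a|^2}{\Im\sigma}+\frac{|b-\tau a|^2}{\Im\tau}\Big).
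$$
Call this quadratic form $Q_T(a,b)$. The form in parentheses has determinant $2+2\cosh d_T$, so $\sqrt{\det Q_T}=2\pi^2/\cosh(d_T/2)$.

For each $T$, choose one vector from each of the $r$ pairs $\pm(a,b)\neq0$ on which $Q_T$ is smallest. The hypotheses of Proposition \ref{gluing} hold. The number of lattice points with $Q_T\leq R$ is $\pi R/\sqrt{\det Q_T}+O(\sqrt R)$. So the sum of $Q_T$ over the chosen vectors is $n^2\sqrt{\det Q_T}/(4\pi)+O(n^{3/2})$, which gives the formula.
\EPf

\subsection{Remark}
We do not prove a matching lower bound for $\nu_n\Vol(M)-\Vol_n(M)$. In particular, we do not know whether the representations of Theorem \ref{explicit} are optimal to order $n^2$.

\subsection{Boundary-unipotent representations of knot groups}

\begin{theorem}\label{knots}
Let $M$ be the exterior of any knot in $S^3$. There is a constant $C$ such that for every $n\geq2$ some boundary-unipotent representation $\rho:\pi_1(M)\to\SO(n,\bC)$ satisfies
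$$
\nu_n\,v_3\|M\|-Cn^2\leq\Vol(\rho)\leq\nu_n\,v_3\|M\|.
$$
\end{theorem}

\Pf Adding trivial summands preserves unipotence. So, as in Theorem \ref{main}, it suffices to treat large $n\equiv1\pmod{2d}$ for some $d$. For odd $n$, the centralizer $U$ of $\exp e$ in $\SO(n,\bC)$ is a unipotent group isomorphic to $\bC^r$. It is therefore enough to find $\rho$ with the stated volume and a regular unipotent meridian.

We argue by induction on the number of JSJ pieces. If the piece $S$ containing $\partial M$ is hyperbolic, Proposition \ref{irreducible} applies. Otherwise the knot is trivial, a torus knot, a cable or a connected sum, and the complement of $S$ in $M$ is a union of knot exteriors with fewer pieces (see \cite{JS,Bu}). We extend the representations of these exteriors by a homomorphism $H_1(S;\bZ)\to U$.

For the unknot or a torus knot, send the meridian to $\exp e$. For a cable, conjugate so that the meridian of the companion maps to $\exp e$. The inner torus of $S$ carries all of $H_1(S;\bQ)$, and $U$ is uniquely divisible, so the homomorphism extends. The meridian of the companion is homologous in $S$ to a non-zero multiple of the meridian of the knot, whose image is therefore regular. For a connected sum, $H_1(S;\bZ)$ is free on the meridian and the longitudes of the summands. We conjugate so that all the meridians map to $\exp e$, and again the homomorphism extends.

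In each case $S$ contributes zero to both $\Vol(\rho)$ and $\|M\|$.
\EPf

\subsection{The set of volumes}

\begin{corollary}
Let $M$ be a closed connected oriented 3-manifold. Every number in the interval $[-v_3\|M\|,v_3\|M\|]$ is within $O(1/n)$ of $\Vol(\rho)/\nu_n$ for some $\rho:\pi_1(M)\to\SO(n,\bC)$. So the finite sets of normalized volumes converge to this interval.
\end{corollary}

\Pf For each $n'\leq n$, Theorem \ref{main} gives a representation of dimension $n'$ and volume $\nu_{n'}\Vol(M)+O(n^2)$. Add trivial summands to reach dimension $n$. Consecutive values of $\nu_{n'}$ differ by at most $n^2/2$. Complex conjugation gives the negative values.
\EPf

\begin{thebibliography}{BBFIPP}

\bibitem[BFG]{BFG} N. Bergeron, E. Falbel, A. Guilloux ; Tetrahedra of flags, volume and homology of SL(3). Geom. Topol. 18 (2014), 1911--1971.

\bibitem[BBFIPP]{BBFIPP} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti ; Isometric embeddings in bounded cohomology. J. Topol. Anal. 6 (2014), 1--25.

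\bibitem[BBI]{BBI} M. Bucher, M. Burger, A. Iozzi ; The bounded Borel class and 3-manifold groups. Duke Math. J. 167 (2018), 3129--3169.

\bibitem[Bu]{Bu} R. Budney ; JSJ-decompositions of knot and link complements in $S^3$. Enseign. Math. 52 (2006), 319--359.

\bibitem[DLSW]{DLSW} P. Derbez, Y. Liu, H. Sun, S. Wang ; Positive simplicial volume implies virtually positive Seifert volume for 3-manifolds. Geom. Topol. 21 (2017), 3159--3190.

\bibitem[DLW]{DLW} P. Derbez, Y. Liu, S. Wang ; Chern--Simons theory, surface separability, and volumes of 3-manifolds. J. Topol. 8 (2015), 933--974.

\bibitem[DGG]{DGG} T. Dimofte, M. Gabella, A. B. Goncharov ; K-decompositions and 3d gauge theories. arXiv:1301.0192.

\bibitem[FW]{FW} E. Falbel, Q. Wang ; Duality and invariants of representations of fundamental groups of 3-manifolds into PGL$(3,\bC)$. J. London Math. Soc. 95 (2017), 1--22.

\bibitem[GTZ]{GTZ} S. Garoufalidis, D. Thurston, C. Zickert ; The complex volume of SL$(n,\bC)$-representations of 3-manifolds. Duke Math. J. 164 (2015), 2099--2160.

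\bibitem[Gr]{Gr} M. Gromov ; Volume and bounded cohomology. Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem[JS]{JS} W. Jaco, P. Shalen ; Seifert fibered spaces in 3-manifolds. Mem. Amer. Math. Soc. 21 (1979), no. 220.

\bibitem[KMW]{KMW} E. Kalfagianni, S. Marasinghe, K. H. Wong ; Asymptotics of Turaev--Viro invariants and PSL$(2,\bC)$-representation volumes. arXiv:2612.03121.

\bibitem[Ko]{Ko} B. Kostant ; Lie group representations on polynomial rings. Amer. J. Math. 85 (1963), 327--404.

\bibitem[Ku]{Ku} T. Kuessner ; Borel class and Cartan involution. arXiv:1711.07443.

\bibitem[MM]{MM} Y. Matsushima, S. Murakami ; On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds. Ann. of Math. 78 (1963), 365--416.

\bibitem[MFP]{MFP} P. Menal-Ferrer, J. Porti ; Local coordinates for SL$(n,\bC)$-character varieties of finite-volume hyperbolic 3-manifolds. Ann. Math. Blaise Pascal 19 (2012), 107--122.

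\bibitem[NZ]{NZ} W. Neumann, D. Zagier ; Volumes of hyperbolic three-manifolds. Topology 24 (1985), 307--332.

\bibitem[PP]{PP} W. Pitsch, J. Porti ; Volumes of SL$_n(\bC)$-representations of hyperbolic 3-manifolds. Geom. Topol. 22 (2018), 4067--4112.

\bibitem[R]{R} A. Reznikov ; Rationality of secondary classes. J. Differential Geom. 43 (1996), 674--692.

\bibitem[So]{So} T. Soma ; The Gromov invariant of links. Invent. Math. 64 (1981), 445--454.

\bibitem[Sou]{Sou} A. R. Sourour ; A factorization theorem for matrices. Linear and Multilinear Algebra 19 (1986), 141--147.

\bibitem[T]{T} W. Thurston ; The geometry and topology of three-manifolds. Princeton lecture notes, 1979.

\end{thebibliography}
\end{document}
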